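# The optimal rate in the long time derivation of the wave kinetic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng and Hani proved that the spectrum of the cubic Schrödinger equation on a box of size $L$, with coupling $\alpha=L^{-\gamma}$, follows the wave kinetic equation throughout its lifespan, with an error $L^{-\theta}$ for some very small $\theta>0$. We prove that the optimal exponent is $\theta=\min(\gamma,\,2(d-1)(1-\gamma))$, for every $d\ge3$ and every $\gamma\in(0,1)$. We also derive the term of order $\alpha$, which is the one-loop correction of the physics literature.

## 1. Introduction

The wave kinetic equation is meant to be the first term of an expansion in the strength of the nonlinearity and the inverse size of the system. That it is the correct first term is now known for as long as its solution exists [DH]. In this paper we determine the size of the next term.

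### 1.1. Setup and the main result

Let $d\ge3$, $\Delta=\frac1{2\pi}\sum_j\partial_{x_j}^2$, $\mathbb Z_L^d=(L^{-1}\mathbb Z)^d$ and $e(z)=e^{2\pi iz}$. On $\mathbb T_L^d=[0,L]^d$ consider
$$(i\partial_t-\Delta)u+\alpha|u|^2u=0,\qquad u(t,x)=L^{-d/2}\sum_{k\in\mathbb Z_L^d}\widehat u(t,k)e(k\cdot x).\tag{NLS}$$
The data are $\widehat u(0,k)=\sqrt{\varphi_{\rm in}(k)}\,g_k$, where $\varphi_{\rm in}\ge0$ is Schwartz and the $g_k$ are independent standard complex Gaussians. Set
$$\alpha=L^{-\gamma},\qquad T_{\rm kin}=\frac1{2\alpha^2},\qquad \beta=L^{-2(d-1)(1-\gamma)}.$$

**1.1.1. The kinetic equation and its first correction.** For a quadruple with $k_1-k_2+k_3=k_4=k$, write $\varphi_i=\varphi(k_i)$ and
$$\Omega=|k_1|^2-|k_2|^2+|k_3|^2-|k_4|^2,\qquad f_\varphi=\varphi_1\varphi_2\varphi_3-\varphi_2\varphi_3\varphi_4+\varphi_1\varphi_3\varphi_4-\varphi_1\varphi_2\varphi_4 .$$
The wave kinetic equation is
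$$\partial_\tau\varphi=\mathcal K(\varphi):=\int f_\varphi\,\delta(\Omega)\,dk_1dk_3,\qquad\varphi(0)=\varphi_{\rm in}.\tag{WKE}$$
Let $\tau_{\max}$ be the lifespan of its Schwartz solution. For a function $g$ of the quadruple define
$$\begin{aligned}\mathcal B_\varphi g={}&(\varphi_1+\varphi_3)\int g(k_1+z,k_3-z)\,dz-(\varphi_2+\varphi_4)\int g(k_2+z,k_4-z)\,dz\\&+2\sum_{i\in\{1,3\},\,j\in\{2,4\}}(\varphi_j-\varphi_i)\int g(k_i+z,k_j+z)\,dz,\end{aligned}$$
where only the modified arguments are shown. The one-loop collision operator is
$$\mathcal K_1(\varphi)(k)=-2\,\mathrm{Im}\int_0^\infty\!\!\int_0^\infty\Big[\int e(s\Omega)\,\mathcal B_\varphi\big(e(s'\Omega)f_\varphi\big)\,dk_1dk_3\Big]ds\,ds'.\tag{1.1}$$
It maps Schwartz functions to Schwartz functions (Section 3.4). Let $\varphi^{(1)}$ solve the linear equation
$$\partial_\tau\varphi^{(1)}=D\mathcal K(\varphi)\varphi^{(1)}+\mathcal K_1(\varphi),\qquad\varphi^{(1)}(0)=0.$$

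**1.1.2. The main result.** As in [DH], expectations are taken on the event that (NLS) has a smooth solution up to time $\tau_*T_{\rm kin}$. By [DH], this event fails with probability smaller than any power of $L^{-1}$.

**Theorem 1.1.** *Fix $d\ge3$, $\gamma\in(0,1)$, a Schwartz function $\varphi_{\rm in}\geq 0$ and $\tau_*\in(0,\tau_{\max})$. There are $c=c(d,\gamma)>0$ and $C$ such that, for large $L$, all $\tau\in[0,\tau_*]$ and all $k\in\mathbb Z_L^d$,*
$$\Big|\,\mathbb E|\widehat u(\tau T_{\rm kin},k)|^2-\varphi(\tau,k)-\alpha\varphi^{(1)}(\tau,k)\Big|\le C\big(\alpha^{1+c}+\tau^d\beta\big).\tag{1.2}$$
*In particular, with $\theta_*=\min(\gamma,\,2(d-1)(1-\gamma))$,*
$$\sup_{\tau\le\tau_*}\sup_{k}\Big|\,\mathbb E|\widehat u(\tau T_{\rm kin},k)|^2-\varphi(\tau,k)\Big|\le CL^{-\theta_*}.\tag{1.3}$$

**Theorem 1.2.** *For every $d\ge3$ there is a nonnegative $\varphi_{\rm in}\in C_c^\infty$ such that, for every $\gamma\in(0,1)$ and $\tau_*\in(0,\tau_{\max})$, the left side of (1.3) is at least $C^{-1}L^{-\theta_*}$ for large $L$.*

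**Remark 1.3.** The two exponents cross at $\gamma_*=\frac{2d-2}{2d-1}$, which is $4/5$ for $d=3$. For $\gamma<\gamma_*$, (1.2) is a two-term asymptotic expansion. For $\gamma>\gamma_*$ the error is dominated by partial revivals of the linear flow at rational multiples of $L^2$.

### 1.2. Background and history

Times shorter than $T_{\rm kin}$ were treated in [BGHS, CG], among other works. Deng and Hani reached small multiples of $T_{\rm kin}$ in [DH21, DH23] and the full lifespan in [DH]. Theorem 1.1 of [DH] is (1.3) with exponent $\eta^{20}$, where $\eta$ is a sufficiently small constant depending on $(d,\gamma)$. One-loop corrections were computed formally by Gurarie [Gu] and by Rosenhaus and Smolkin [RS]. We know of no earlier rigorous derivation of such a correction on the kinetic time scale, and of no sharp rate.

### 1.3. The difficulty

The spectrum is a sum of diagrams of order up to a power of $\log L$. The estimates of [DH23, DH] gain a small power of $L$ per unit of complexity, which makes this sum converge. For (1.2) we need more: apart from explicit families, every diagram must be $O(\alpha^{1+c})$. This includes chains of interactions with small momentum transfer, whose individual terms are large.

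### 1.4. The strategy

From [DH] we use only the existence of the solution and the validity of its layered expansion (Theorem 2.1). All estimates of diagrams are proved below.

*Idea 1: Resummation.* We reorganize the expansion by the cumulant hierarchy, in the spirit of Lukkarinen and Marcozzi [LM], and never expand the second cumulant. The cancellation between vines found in [DH23] then reduces to a single difference $n(k)-n(k+\xi)$.

*Idea 2: A sharp count.* For vertices with large momentum transfer we count loops as in Lukkarinen and Spohn [LS], in an order given by a greedy algorithm. One step of the count gains a full factor $\alpha$, and another gains $\alpha^c$.

*Idea 3: Cutting and Galilean invariance.* We cut the remaining vertices, and integrate the overall translation of the momenta in each resulting component. The cutting operation, the threshold $\alpha^{1-\eta}$ and the monotonicity of times along ladders are ideas from [DH23, DH].

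### 1.5. Future horizons

We keep the Schwartz hypothesis of [DH], and we treat only the square torus with $\gamma<1$. For $\gamma\geq\gamma_*$ we determine the size of the leading error but not its profile.

## 2. Preparations for the proof

### 2.1. First reductions and notation

Let $M$ be the mean of $|u|^2$ and $a_k=e(-|k|^2t)e^{-2i\alpha Mt}\widehat u(t,k)$. Then
$$\partial_ta_k=i\alpha L^{-d}\sum_{k_1-k_2+k_3=k}\Upsilon(k_1-k,k_3-k)\,e(t\Omega)\,a_{k_1}\overline{a_{k_2}}a_{k_3},\qquad\Upsilon(x,y)=1-\mathbf 1_{x=0}-\mathbf 1_{y=0}.\tag{2.1}$$
Put $T=\tau_*T_{\rm kin}$, so that $T\asymp\alpha^{-2}$ and $(T/L^2)^{d-1}\asymp\beta$. Always $t=\tau T_{\rm kin}$. Fix
$$\eta=\min\Big(\frac1{100},\frac{1-\gamma}\gamma\Big),\qquad\varepsilon=\alpha^{1-\eta},\qquad\text{so that}\quad L^{-1}\le\alpha^{1+\eta},\quad \alpha T/L\lesssim\alpha^\eta .$$
The letter $c$ denotes small positive constants depending on $(d,\gamma)$, and $A$ is an arbitrarily large exponent. We also fix $s_0=L^{c_0}$ with $c_0=c_0(d,\gamma)$ small.

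Write $\sum^*=L^{-d}\sum$ for each summation over $\mathbb Z_L^d$, $\|F\|_2^2=\sum^*|F|^2$, and $\langle z\rangle_L=1+\mathrm{dist}(z,L\mathbb Z^d)$. A *box* is a cube of side $O(1)$. A *bump* is a translate of a function from a bounded subset of $C_c^\infty$. Two arithmetic functions are studied in Appendix A:
$$\omega(s)=\frac1L\#\Big\{h\in\mathbb Z:|h|\le L,\ \mathrm{dist}\Big(\frac{2sh}{L^2},\mathbb Z\Big)\le\frac1L\Big\},\qquad W(\xi)=T\sum\nolimits^*_{|z|\le1}\mathbf 1_{|\xi\cdot z|\le1/T}\quad(\xi\ne0).$$

### 2.2. The layered expansion

Let $\tau_*/\delta$ be an integer and $t_p=p\delta T_{\rm kin}$. Given real functions $F_p$ on $\mathbb Z_L^d$, define formal cumulants as follows.

Replace $\alpha$ by $\lambda\alpha$ in (2.1). On the layer $[t_p,t_{p+1})$, expand $a(t)$ in its Picard series starting from $a(t_p)$, and express the cumulants of $a(t)$ through those of $a(t_p)$. The second cumulant of $a(t_p)$ is declared to be $F_p$. Its higher cumulants are the formal series produced by the previous layer, and vanish if $p=0$.

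Denote the resulting second cumulant by $\sum_m\lambda^mn_m(t,k)$. Up to rescaling of time, $n_m$ is the sum of $\mathcal K_{\mathcal Q}$ over the canonical layered couples of order $m$ [DH, Definitions 3.7–3.8 and Section 3.6].

**Theorem 2.1** ([DH, Propositions 3.9 and 3.11, and Section 3.7]). *Let $\delta$ be small enough and $L$ large. There are real functions $F_p$, with $F_0=\varphi_{\rm in}$, and integers $(\log L)^2\le N_p\le(\log L)^C$, such that:*

1. *$F_p$ extends to $\mathbb R^d$ with $|\partial^\mu F_p|\le C_1\langle k\rangle^{-40d}$ for $|\mu|\le40d$, where $C_1$ does not depend on $\delta$;*
2. *$\mathbb E|\widehat u(t,k)|^2=\sum_{m\le N_{p+1}}n_m(t,k)+O(L^{-A})$ for $t\in[t_p,t_{p+1}]$;*
3. *$F_{p+1}(k)=\sum_{m\le N_{p+1}}n_m(t_{p+1}-,k)+O(L^{-A}\langle k\rangle^{-40d})$.*

Times inside a layer are covered by the last paragraph of [DH, Section 3.7]. We put $N=\max_pN_p$.

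### 2.3. Diagrams

A *diagram* is a connected graph with $V$ vertices, each having two labelled $+$ slots and two labelled $-$ slots. Every line joins a $+$ slot to a $-$ slot, and loops at a single vertex are allowed. One vertex is the *root*, and one of its $-$ slots is marked.

A *flow* assigns momenta $k_\ell$ to the lines, conserved at each vertex, with momentum $k$ at the marked slot. Flows have $V$ free momenta. If $v$ has momenta $k_1,k_3$ at its $+$ slots and $k_2,k_4$ at its $-$ slots, its *gaps* are $x_v=k_1-k_4$ and $y_v=k_3-k_4$, and $\Omega_v=-2x_v\cdot y_v$. The gaps are unchanged when all momenta are translated by the same vector.

Give the vertices times $t_v\geq0$, the root being the latest. A line at $v$ goes *up* if its other end is later. The times are *admissible* if the following holds.

> **(Adm)** If a nonempty set of non-root vertices is joined to its complement by exactly two lines, then their outer endpoints are not both later than the whole set.

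For a non-root vertex put
$$\mathcal V_v=\prod_{\ell\text{ a loop at }v}n(t_v,k_\ell)\ \sum_{\ell\text{ up at }v}\sigma_\ell\prod_{\ell'\ne\ell\text{ up at }v}n(t_v,k_{\ell'}),$$
where $\sigma_\ell=1$ at a $-$ slot and $\sigma_\ell=-1$ at a $+$ slot. For the root keep only the first product.

**Lemma 2.2.** *Inside each layer the series $n=\sum\lambda^mn_m$ satisfies*
$$\partial_tn(t,k)=2\,\mathrm{Re}\sum_{\rm diagrams}(i\lambda\alpha)^V2^{1-V}\int_{\rm admissible}\sum\nolimits^*_{\rm flows}\prod_v\Upsilon(x_v,y_v)\,e(t_v\Omega_v)\,\mathcal V_v ,\tag{2.2}$$
*where the root has time $t$ and $\mathrm{Re}$ acts on coefficients.*

*Proof.* Differentiating a cumulant replaces one of its arguments by three, through (2.1). The result is a sum of products of cumulants, over partitions in which every block contains a new argument. Keep each second cumulant as a factor $n$ at the current time. Write each higher cumulant as the integral of its derivative from time $0$; this is legitimate because it vanishes initially and is continuous across layers. Iterate.

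Each step creates a vertex. The differentiated argument occupies one of two equivalent slots, which accounts for $\sigma_\ell/2$, and the second cumulants give the other factors in $\mathcal V_v$. At any time, the blocks still to be expanded correspond to the connected components formed by the earlier vertices. Each must have at least four outgoing lines, and this is (Adm). ∎

### 2.4. Norms and the main estimates

Fix a bump $\chi$ with $\sum_{j\in\mathbb Z^d}\chi(k-j)=1$. An *atom* is a function
$$\mathbf 1_I(t)\,e(\mu t)\,\chi(k-j)\,e(y\cdot k)$$
on $[0,T]\times\mathbb Z_L^d$, where $I$ is an interval. Its *weight* is $w=\langle j\rangle+\langle y\rangle$.

For $i=0,1$, let $\|f\|_i$ be the infimum of $\int w^i\,d|\nu|$ over representations of $f$ as a superposition of atoms with measure $\nu$. For functions of $k$ alone, omit the time factors. These norms dominate the supremum norm. We allow coefficients that are polynomials in $\lambda$, normed by $|\sum c_m\lambda^m|=\sum2^m|c_m|$.

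Let $\Psi[n](t)$ be the integral over $[0,t]$ of the right side of (2.2), restricted to $V\le N$. The diagram with two vertices joined by four lines contributes
$$\mathcal S[n](t,k)=4\lambda^2\alpha^2\,\mathrm{Re}\int_0^t\!\!\int_0^{t'}\sum\nolimits^*_{k_1,k_3}e(s\Omega)f_{n(t'-s)}\,ds\,dt'.$$
Here $\Upsilon$ has been dropped because $f_n=0$ when a gap vanishes. Let $\mathcal R[n]$ be the part of $\mathcal S[n]$ with $s>L$. Let $\mathcal D[n]$ be the contribution of three vertices joined pairwise by two lines, whose times lie within $s_0$ of each other. Write $\Psi=\mathcal S+\mathcal D+\mathcal E$.

**Proposition 2.3.** *The trilinear map $n\mapsto\sum^*e(s\Omega)f_n$ on functions of $k$ has norm at most $C_d\,\omega(s)^d$, in both $\|\cdot\|_0$ and $\|\cdot\|_1$. Moreover, if $\|n\|_1\lesssim1$, then*
$$\|\mathcal D[n]+\mathcal E[n]\|_1\lesssim\alpha^c,\qquad\|\mathcal E[n](t)\|_0\lesssim\alpha^{1+c}+\tau^{d+1}\beta .$$

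**Proposition 2.4.** *Let $\lambda=1$, and let $\psi$ be $C^1$ in $\tau$ with values in the Schwartz space. Then, in the norm $\|\cdot\|_0$,*
$$\mathcal S[\psi](t)=\int_0^\tau\mathcal K(\psi)+\mathcal R[\psi](t)+O(\alpha^2),\qquad\mathcal R[\psi](t)=O(\alpha^2+\tau^d\beta),$$
$$\mathcal D[\psi](t)=\alpha\int_0^\tau\mathcal K_1(\psi)+O(\alpha^{1+c}).$$

### 2.5. Proof of Theorem 1.1

Let $M_0$ bound all $\|F_p\|_1$, independently of $\delta$. We claim that, for $m\le N$, the truncation $n^{\le m}$ has norm $\|\cdot\|_1$ at most $2M_0$ on each layer.

On the $p$-th layer, $n^{\le m+1}$ is a truncation of $F_p+\Psi[n^{\le m}](t)-\Psi[n^{\le m}](t_p)$. By Proposition 2.3 and $\int_0^T\omega^d\lesssim1$, this has norm at most $M_0+C_d\delta M_0^3+O(\alpha^c)$. The claim follows by induction if $\delta$ is small.

From now on let $n$ be the value of $n^{\le N}$ at $\lambda=1$. Because of the factors $2^m$ in the norm, all terms of order above $(\log L)^2$ contribute $O(L^{-A})$. By Theorem 2.1(3), the jumps between layers are also $O(L^{-A})$ in $\|\cdot\|_0$. Hence $\mathbb E|\widehat u|^2=n+O(L^{-A})$ and
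$$n(t)=\varphi_{\rm in}+\mathcal S[n](t)+\mathcal D[n](t)+O(\alpha^{1+c}+\tau^{d+1}\beta).\tag{2.3}$$

By Proposition 2.4, $\psi=\varphi+\alpha\varphi^{(1)}$ satisfies the same equation with error $O(\alpha^{1+c}+\tau^d\beta)$. Let $r(\tau)$ be the supremum of $\|n-\psi\|_0$ over times up to $t$. The difference of the $\mathcal S$ terms is $O(\int_0^\tau r)$ by Proposition 2.3. The difference of the $\mathcal D$ terms is trivially $O(\alpha s_0^2\,r(\tau))$. Gronwall's inequality gives $r(\tau)\lesssim\alpha^{1+c}+\tau^d\beta$, which is (1.2). ∎

Inserting this bound into (2.3), we record for Section 6 that
$$n(t)-\varphi(\tau)=\mathcal R[\varphi](t)+O(\alpha+\tau^{d+1}\beta).\tag{2.4}$$

## 3. Sunsets and triangles

### 3.1. Reduction to atoms

In each $\mathcal V_v$ choose the distinguished line $\ell$, and call it the *response line* of $v$. Response lines go up, so following them leads to the root. Every other line carries $n$, evaluated at the earlier of its two times.

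Expand these factors in atoms, with weights $w_\ell$, and insert the partition of unity on the response lines. A response momentum is a signed sum of the other three at its lower vertex, so there are at most $C^V$ choices of boxes. Every line now carries a bump times a plane wave.

Translating all momenta shows that the amplitude is $e(Y\cdot k)$, with $|Y|\lesssim V\max w_\ell$, times a function of $k\in\mathbb R^d$ supported in a box within distance $O(V\max w_\ell)$ of the origin. Derivatives of this function fall on the bumps. So it suffices to bound the amplitude pointwise in $k$, at a cost $V^{O(1)}$. For $\|\cdot\|_0$ we may lose $\prod w_\ell$. For $\|\cdot\|_1$ we may lose the same product with its largest factor omitted.

Let $g(t)$ be an amplitude as a function of the root time. Its primitive is a superposition of steps, of total mass $\int|g|$. Alternatively, suppose that $|\int g(t)e(\mu t)\,dt|\le B$ for all $\mu$, where $B\ge L^{-CV}$. Expand $g$ in a Fourier series, and use the trivial bound $|g|\le L^{CV}$ and Plancherel for very high modes. The primitive is then a superposition of steps and characters of mass $O(BV\log L)$. We apply either bound to each Fourier coefficient in $k$.

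### 3.2. Pieces

A *sunset* is a pair of non-root vertices joined by three lines. A *triangle* is a triple of non-root vertices $1,2,3$, with double lines $12$ and $23$ and a single line $13$. Both are called *pieces*, and two lines leave each piece.

Remove a piece, join these two lines, and repeat as long as possible. The result is the *reduced diagram*. Each of its lines carries a chain of pieces, and each line of a piece carries a chain of *children*. A piece without children is *bare*. The *window* of a piece is the interval spanned by its own times, the *width* is its length, and the *top* is its right end. Following response lines shows that the top of a piece is later than all its descendants.

Parametrize the momenta of a piece by its external momentum and by differences. Keep bumps in these differences. Expand the bumps on its lines, and the factors $\Upsilon$, in plane waves; note that $\mathbf 1_{x=0}$ is an average of plane waves. This costs $C^V$ in total. Since the $\Omega_v$ depend only on differences, the sum factorizes. Each piece leaves a plane wave on the line carrying it, and a scalar $\alpha^2S$ or $\alpha^3S$.

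**Lemma 3.1.** *A sunset of width $s$ satisfies $|S|\lesssim\omega(s)^d$. A triangle satisfies $\iint|S|\,dt_1dt_3\lesssim1$, and widths larger than $s_0$ contribute $O(\alpha^c)$ to this integral.*

*The same holds if $\Upsilon$ is replaced by the large gap cutoff of Section 4 and the momenta on internal lines jump by fixed vectors $\xi_r$, each jump carrying a phase $e(\pm2t_r\xi_r\cdot k_\ell)$ with $t_r$ fixed.*

*Proof.* For a sunset the phase is $\pm2s\,x\cdot y$ plus linear terms, and Lemma A.1 applies.

Close a triangle by joining its two external lines. The three double lines are then either all parallel or all antiparallel.

In the parallel case let $P$ be the total momentum of a double line. In each class of $P$ modulo $2\mathbb Z_L^d$, the quadratic part of the phase is $2\sum_{ij}\pm(t_i-t_j)|z_{ij}|^2$, where the three $z_{ij}$ are independent lattice variables. So $|S|\lesssim\prod_{ij}\omega(t_i-t_j)^{d/2}$. Both claims follow from Young's inequality and (A.2) with exponent $3d/4>2$.

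In the antiparallel case, each vertex $i$ has a gap $\xi_i=\pm\xi+\text{const}$, where $\xi$ is one of the summation variables. In this case we first write
$$\Upsilon(\xi,y)=\mathbf 1_{\xi\ne0}(1-\mathbf 1_{y=0})-\mathbf 1_{\xi=0}\mathbf 1_{y=0},$$
and do not expand $\mathbf 1_{\xi\neq 0}$. The last term leaves one flow, which contributes $T^2L^{-3d}$. For the other terms, and for large gap cutoffs, all $\xi_i\ne0$. Summing over the momenta circulating in the two double lines gives
$$|S|\lesssim\sum\nolimits^*_\xi\langle2t_1\xi_1-2t_2\xi_2+a\rangle_L^{-A}\,\langle2t_3\xi_3-2t_2\xi_2+a'\rangle_L^{-A},$$
where the signs of the $\xi_i$ are chosen so that their differences are constant, and $a,a'$ do not depend on $t_1,t_3,\xi$. By Lemma A.2 the integral is $O(\sum^*W(\xi_1)W(\xi_3))=O(1)$.

Now suppose that $|t_1-t_2|>s_0/2$; the other case is symmetric. Integrate in $t_3$ first. The values of $\xi$ with $W(\xi_3)>L^{c'}$ contribute $O(\alpha^c)$, by Cauchy–Schwarz and Lemma A.2. The others contribute $L^{c'}\int_{s_0/2}^T\omega^d$, which is $O(\alpha^c)$ for small $c'$. ∎

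By this lemma and (A.2), integration over the times of a piece gives the following bounds.

| | no constraint | with a factor $\text{width}/T$, or with a given time in the window |
|---|---|---|
| sunset | $1$ | $\alpha^2+\beta$ |
| triangle | $\alpha$ | $\alpha^{1+c}$ |

We integrate children before their parents, and use two consequences of the time ordering.

**(P1)** *A sunset which is not bare gains $V(\alpha^2+\beta)$.* By (Adm), one of its children has its top inside the window. We choose this child, and its time integral then gains $\text{width}/T$.

**(P2)** *A run of $m$ consecutive bare sunsets contributes $C^m/m!$.* The top vertex of each has a line going up, which must leave the sunset. So the sequence of tops has no interior local maximum, and these times fill a volume at most $(2T)^m/m!$.

A sunset whose position is constrained otherwise, such as the child in (P1), is taken out of its run.

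### 3.3. Summation over diagrams

Section 4 introduces *ladder runs*, which also contribute $C^m/m!$. Let $\rho$ be the number of vertices outside runs of either kind. The following bound is then summable:
$$C^V\,V^{O(\rho)}\,\alpha^{c\rho}\prod_{\rm runs}\frac1{m!}.\tag{3.1}$$

Indeed, there are $V^{O(\rho)}$ choices for the reduced diagram without its ladder runs, for the positions of its $O(\rho)$ ladder runs, and for the pieces outside runs. A run of length $m$ has $C^m$ shapes. Runs of sunsets can be inserted at $O(\rho+\text{number of rungs})$ places, and summing over the length gives a constant at each place. Summing next over the lengths of the ladder runs leaves $(CN^C\alpha^c)^\rho$, and $N\le(\log L)^C$. When $\rho=O(1)$, the factorials absorb $V^{O(1)}$, so no power of $\alpha$ is needed.

### 3.4. The leading diagrams

Suppose the reduced diagram is the one in $\mathcal S$ or in $\mathcal D$. Cutting the marked line turns it into a sunset or a triangle, so Lemma 3.1 applies. This proves the first assertion of Proposition 2.3 and the bound $\|\mathcal D\|_1\lesssim\alpha$. Triangles of width larger than $s_0$ contribute $O(\alpha^{1+c})$.

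If such a diagram carries pieces, then by (Adm) one of them has its top in the window of the reduced diagram. For the triangle this gives $O(\alpha^{1+c})$. For the sunset, with root time at most $t$, it gives
$$\alpha^2t\int_0^t\alpha^2s\,\omega(s)^d\,ds\lesssim\alpha^2+\tau^{d+1}\beta .$$
All remaining pieces are summed by (P1), (P2) and Section 3.3. So these diagrams satisfy Proposition 2.3.

The same computations apply with integrals in place of sums. A sunset is then $O(\langle s\rangle^{-d})$. A triangle is $O(\langle\text{width}\rangle^{-d})$ or $O(\prod\langle t_i-t_j\rangle^{-d/2})$. These bounds hold with any power of the weight $w$. Hence $\mathcal K$ and $\mathcal K_1$ are bounded multilinear maps in each such norm, and $\varphi^{(1)}$ is Schwartz.

*Proof of Proposition 2.4.* The function $f_\psi$ is Schwartz in $(k,x,y)$. For $s\le L$, Poisson summation replaces $\sum^*e(s\Omega)f_\psi$ by the integral, with error $O(L^{-d})$ in every Schwartz norm. After integration in $s$ this error is $L^{1-d}\le\alpha^2$.

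The integral is $O(\langle s\rangle^{-d})$, and $\int s\langle s\rangle^{-d}\,ds<\infty$. So replacing $\psi(t'-s)$ by $\psi(t')$ and extending the $s$ integral to infinity cost $O(\alpha^2)$ in total. Since $\mathrm{Re}\int_0^\infty e(s\Omega)\,ds=\frac12\delta(\Omega)$, we obtain $\int\mathcal K(\psi)$. The bound on $\mathcal R$ follows from (A.2).

In $\mathcal D$ the width is at most $s_0$. So we may replace sums by integrals, replace $\Upsilon$ by $1$ and evaluate $\psi$ at the root time, with total error $O(\alpha^{1+c})$. We may then remove the restriction on the width, with the same error.

It remains to identify the coefficient. In the hierarchy for the fourth cumulant $\kappa$, written in the variables $e(|k|^2t)a_k$, the terms that produce $\mathcal S$ and $\mathcal D$ are
$$\partial_t\kappa=2\pi i\Omega\kappa-2i\alpha L^{-d}f_\psi+i\alpha\mathcal B_\psi\kappa,\qquad\partial_tn=2\,\mathrm{Re}\Big(i\alpha L^{-d}\sum\kappa\Big).$$
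Iterating once in $\mathcal B_\psi$ gives $\partial_tn=2\alpha^2(\mathcal K+\alpha\mathcal K_1)$, with $\mathcal K_1$ as in (1.1). ∎

## 4. Large gap graphs

Let $\vartheta$ be an even bump equal to $1$ on the unit ball. Put $\vartheta_x=\vartheta(x/\varepsilon)$. The *large gap cutoff* is $(1-\vartheta_x)(1-\vartheta_y)$. It forces $|x|,|y|\ge\varepsilon$, and it is a superposition of plane waves of mass $O(1)$.

Let $\Gamma$ be a connected graph with slots as in Section 2.3, all of whose vertices carry this cutoff. The momentum of one edge is fixed. There are $h$ *special* edges, on which the momentum may jump by a fixed vector and the weight is any bounded function supported in a box. Every other edge carries a bump times a plane wave. We assume that every triple edge contains a special edge or the root.

A vertex is either *active* or *frozen*. An active vertex carries $\alpha D_v(\Omega_v)$, where $|D_v(\Omega)|\lesssim T\langle T(\Omega-\mu_v)\rangle^{-1}$. A frozen vertex carries $\alpha e(t_v\Omega_v)$. Let $I(\Gamma)$ be the normalized sum over flows of the product of all these factors.

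A *rung* is a pair of vertices joined by exactly two edges. A *ladder run* is a sequence of rungs, in which each vertex of a rung is joined to a different vertex of the next, and which touches neither a special edge nor the root.

**Proposition 4.1.** *One can choose, depending only on the graph, an integer $\nu_1\ge0$ and a set of frozen vertices with the following properties. The frozen vertices form $O(r)$ ladder runs, where $r\lesssim\nu_1+h+1$ is the number of active vertices, and*
$$|I(\Gamma)|\le C^{|\Gamma|}L^{o(1)r}\,\alpha^{\eta\nu_1}\prod_{\rm frozen\ rungs}\alpha^2\omega(t_v-t_{v'})^d .\tag{4.1}$$

*Suppose in addition that $\Gamma$ is 4-edge-connected, that $|\Gamma|\ge4$, and that all weights are bumps times plane waves. Then $\nu_1\ge1$, and $\alpha^{\eta\nu_1}$ can be replaced by $\alpha^{1+\eta\nu_1/2}$. If $\Gamma=K_5$, this improvement costs a factor $R$, where $R\geq1$ bounds the differences between the momenta.*

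### 4.1. The algorithm

Delete the fixed edge. After this deletion, and after each later step, *clean up*: delete all bridges, and discard isolated vertices, which are said to have type 0. The remaining degrees are $2$, $3$ or $4$, and each component has a vertex of degree less than $4$.

If there is a vertex of degree $2$, remove it (type 1). Otherwise remove a vertex of degree $3$ (type 2). A vertex of type $i$ lowers the cycle rank by $i$. If $\nu_i$ is the number of vertices of type $i$, then $\nu_1+2\nu_2=|\Gamma|$, and so
$$\nu_0=\nu_2.\tag{4.2}$$

The bridges created by removing $v$ form a tree. Its nodes are bridgeless components or single vertices, and each leaf contains a neighbour of $v$. Let $q$ be the number of nodes that are not single vertices. Call a step *quiet* if it has type 2, if $q=1$, and if it leaves no vertex of degree $2$.

A leaf consisting of a single vertex needs two edges to $v$. It follows that a quiet step has one of two forms.

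* *Plain step.* There are no bridges, and $v$ has three distinct neighbours of degree $4$. The number $V_3$ of vertices of degree $3$ increases by $2$.
* *Rung step.* The vertex $v$ forms a rung with another vertex of degree $3$, which is then discarded. Two distinct vertices drop from degree $4$ to degree $3$, and $V_3$ is unchanged.

Call a vertex of degree $3$ *paired* if it forms a rung with another vertex of degree $3$. We choose the type 2 vertices by the following rule, except that the very first step may be prescribed.

1. If the last step was a rung step and the two vertices that dropped to degree $3$ are paired with each other, remove one of them. This is a *continuation*.
2. Otherwise remove an unpaired vertex, if there is one.
3. Otherwise remove any vertex of degree $3$.

Freeze each quiet continuation rung that touches neither a special edge nor the root.

*Counting the active vertices.* A component disappears only through a type 1 step or as a triple edge. Hence $\sum(q-1)_+\lesssim\nu_1+h+1$, where the sum runs over all steps. A step that is not quiet has type 1, or is followed by a type 1 step, or has $q\ne1$. So there are $O(\nu_1+h+1)$ such steps.

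The tree of bridges has at most three leaves. Therefore a step that is not quiet lowers $V_3$ by $O(1+q)$. Since $V_3$ ends at zero, there are $O(\nu_1+h+1)$ plain steps.

Rule 3 is used only when all vertices of degree $3$ are paired, and continuations preserve this property. When the continuations stop, an unpaired vertex has appeared, so the next step is not a rung step. Thus there are $O(\nu_1+h+1)$ rung steps which are not continuations. Special edges and the root prevent only $O(h+1)$ continuations from being frozen. With (4.2), this gives $r\lesssim\nu_1+h+1$.

### 4.2. Proof of (4.1)

A type $i$ step determines $i$ new momenta, and the momenta of the new bridges are then fixed. This writes $I(\Gamma)$ as an iterated sum, which we estimate starting from the last step. Each $\Omega_v$ takes $O(L^{2d})$ values, so at a cost $\log L$ we may restrict it to an interval of length $1/T$. Each active vertex contributes $\alpha T$, times the following counting factor.

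For type 0 the factor is $1$. For type 2 it is $L^{o(1)}/T$, by Lemma A.3. By (4.2), the active vertices of these two types together contribute $L^{o(1)r}$.

For type 1, the free momentum is confined near a sphere or near a hyperplane whose normal $\xi$ is a gap. The vertex therefore contributes
$$\alpha L^{o(1)}\quad\text{or}\quad\alpha W(\xi)L^{o(1)},\qquad\text{and}\quad\alpha W(\xi)\lesssim\alpha/\varepsilon+\alpha T/L\lesssim\alpha^\eta.\tag{4.3}$$

Now consider a frozen rung $(v,v')$. Let $k$ and $k'$ be the momenta of the two edges of $v$ that lie along the ladder, before and after the rung. Given the steps preceding the ladder, all later steps depend on the ladder only through $k'$. So the rung acts as an operator on functions of $k'$. Its phase is
$$(t_v-t_{v'})\Omega_v+t_{v'}(\Omega_v+\Omega_{v'}).$$
The second term is a function of $k$ plus a function of $k'$, and so gives unimodular multipliers. Up to sign, $k'-k$ equals $x_v$, $y_v$ or $x_v+y_v$.

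After the cutoffs are expanded in plane waves, what remains is a convolution. Its symbol is a sum as in Lemma A.1. So the rung has norm $O(\alpha^2\omega(t_v-t_{v'})^d)$ on $\ell^2$. Every ladder run is preceded by an active rung, and Lemma A.3 applied to that rung needs only an $\ell^2$ bound on the later steps. This proves (4.1).

### 4.3. The sharp gain

Assume now the additional hypotheses.

*We may fix any edge we like.* Translate each flow so that the chosen edge has momentum zero. The gaps do not change. Insert bumps in the new momenta and expand the old bumps in plane waves. This costs $C^{|\Gamma|}$. The edge that was originally fixed is declared special.

*One type 1 vertex gains $\alpha$.* Let $u$ be the first type 1 vertex. By (4.3), we need only consider the factor $W(\xi)$, where $\xi$ is a gap of $u$. This gap is not constant on flows, since otherwise two edges at $u$ would form a cut.

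Take the last earlier step on which $\xi$ depends, treating a ladder run and the active rung before it as one step. A simple cycle changes $\xi$ with coefficient $0$ or $\pm1$. Hence $\xi=\pm k_\ell+\text{const}$, where $\ell$ is one of the three edges of that step, or one of the last edges of the ladder. At this step Lemma A.3 uses only $\|W\|_2\lesssim1$. So $u$ contributes $\alpha L^{o(1)}$, and $\alpha^{\eta\nu_1}$ improves to $\alpha^{1+\eta(\nu_1-1)}$.

*We can arrange $\nu_1\ge2$, unless $\Gamma=K_5$.* There are no triple edges, so the last step has type 1. Moreover $\Gamma-v$ is bridgeless for every $v$: each side of a bridge would need three edges to $v$.

If $\Gamma$ has a double edge, fix another edge at one of its ends $v$, and remove $v$ first. The next step has type 1. It leaves cycle rank $|\Gamma|-3\ge1$, so $\nu_1\ge2$.

Suppose that $\Gamma$ is simple and $\nu_1=1$. After the first step $V_3=4$. The only type 1 step is the last one, so all steps between the first and the last type 2 step are plain. The last type 2 step creates no bridge and leaves a cycle, all of whose vertices are neighbours of the removed vertex. So it starts from $K_4$, where $V_3=4$. Since plain steps increase $V_3$, there are none, and $\Gamma=K_5$.

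*The graph $K_5$.* Orient the edges from $+$ to $-$. A vertex and its two successors form a transitive triangle. Remove the other two vertices first, by type 2 steps. The remaining momentum is confined both near a sphere and near a hyperplane. By Lemma A.3 the total is
$$L^{o(1)}(\alpha T)^5\,T^{-2}\Big(\frac1{T\varepsilon}+\frac1L\Big)\Big(\frac1T+\frac RL\Big)\lesssim L^{o(1)}R\,\alpha^{1+2\eta}.$$
This completes the proof of Proposition 4.1. ∎

In our applications, the later vertex of a frozen rung has a response line leading up to a neighbouring rung. So, as in (P2), integrating over the times of a ladder run of length $m$ gives $C^m/m!$.

## 5. Small gaps and proof of Proposition 2.3

It remains to treat reduced diagrams other than those of Section 3.4. We show that they satisfy (3.1) with an additional factor $\alpha^{1+c}$ in $\|\cdot\|_0$, and satisfy (3.1) in $\|\cdot\|_1$. By Section 3.1, we integrate over all times, including the root time, against a character.

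### 5.1. Cutting

At each vertex of the reduced diagram write
$$\Upsilon=(1-\vartheta_x)(1-\vartheta_y)+\mathbf 1_{x,y\ne0}\,\vartheta_x\big(1-\tfrac12\vartheta_y\big)+\mathbf 1_{x,y\ne0}\,\vartheta_y\big(1-\tfrac12\vartheta_x\big)-\mathbf 1_{x=y=0}.$$
The first term is the large gap cutoff.

For the second term, cut the vertex into two *halves*, with slots $(k_1,k_4)$ and $(k_2,k_3)$. Join them by a *link* with momentum $\xi=x$, so that $0<|\xi|\lesssim\varepsilon$. Expand the factor that depends on $y$ as $\int e(z\cdot y)\,d\mu(z)$, where $\mu$ has mass $O(1)$. Each half then carries a plane wave of frequency $\pm(z-2t_v\xi)$. The third term is symmetric. The fourth is treated in the same way, with $\xi=0$ and $z$ uniformly distributed on $\mathbb T_L^d$.

We may assume that no link is a bridge. A bridge forces $\xi=0$, which kills the second and third terms. For the fourth term we may use either of the two ways of cutting. They cannot both give bridges, since a graph with even degrees has no bridge.

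The *response half* of a cut vertex is the one containing its response line, or the marked slot if the vertex is the root. The other half is the *source half*.

Deleting the links leaves *components*. The root component is the one containing the marked slot. The large gap vertices of a component form a graph $\Gamma$, possibly empty, whose edges are special if they carry halves.

Let $b$ be the number of links. Let $\varkappa$ be the cycle rank of the graph formed by the components and the links. The momenta $\xi$ have $\varkappa$ free variables. Following response lines shows that each non-root component has a source half. Call it a *relay* if it has exactly one. Counting source halves, and using that every component has at least two halves when $b\ge1$, we find:

> **(5.1)** At most $\varkappa$ non-root components are not relays. At most $2\varkappa$ relays have more than one response half.

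### 5.2. Decoupling the times

We freeze the times of the links, of the pieces, and of the ladder runs given by Proposition 4.1. We also freeze the set $X$ of Section 5.3 when it is a sunset or a triangle. Fix these times, and fix $\xi$ and $z$ for each link.

Order the $r$ active times among themselves, and relative to the frozen times and the endpoints of the intervals in the atoms. There are $V^{O(r)}$ cases. In each case the time dependence reduces to characters, intervals, and at most $r$ factors $\mathbf 1_{t_v<t_{v'}}$.

Replace each of the latter by the Fejér mean, of degree $L^{AV}$, of its $2T$-periodic extension. These means are bounded by $1$, and their coefficients have sum $O(V\log L)$. By the trivial bound on amplitudes, the error is negligible.

Each active time can now be integrated, which gives the factors $D_v$ of Section 4. The amplitude becomes a product over components. Of the ordering conditions we retain only those consequences that concern frozen times.

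Apply Proposition 4.1, (P1) and (P2) to a component, and integrate over its frozen times other than those of the links. We call the result the *standard bound*. It consists of the factorials of the runs, losses $C^V$ and $L^{o(1)}$ per vertex or half outside runs, and a gain $\alpha^c$ for each type 1 vertex, each triangle and each sunset that is not bare.

In a non-root component, the momentum $K$ of the fixed edge must still be summed. Translating all its momenta by $K$ changes the bumps, and multiplies everything else by $e(K\cdot P)$, where
$$P=\sum_{\rm halves}\pm(z-2t_v\xi)+\text{const}.$$
Derivatives in $K$ fall on the bumps. By Poisson summation, the standard bound therefore holds with an extra factor
$$V^{O(1)}\langle P\rangle_L^{-d-1}.\tag{5.2}$$

### 5.3. The gain from a relay

**Lemma 5.1.** *A relay satisfies the standard bound, with (5.2), multiplied by one of the following:*

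*(a) $|\xi|$, where $\xi$ is the momentum of the link at one of its response halves;*

*(b) $\alpha^{1+c}+\beta$.*

*This costs at most one of the weights $w_\ell$ of its own lines.*

*Proof.* We split according to whether the second line of each response half goes up or down. This splitting, and the pairing below, are done before $n$ is expanded in atoms.

Suppose that some response half has both lines going up, and take the first such half in a fixed enumeration. Either line can be its response line. The two choices have the same time domain and opposite signs. Their sum contains $n(t_v,k')-n(t_v,k'+\xi)$. For an atom, this is $|\xi|w_\ell$ times a bump times a plane wave, which gives (a).

From now on every response half has one line going down. If $\Gamma$ is nonempty, cut the edge that carries the source half. Let $X$ be a minimal nonempty set of vertices of $\Gamma$ which exactly two edges or half-edges leave. By minimality, joining these two gives a 4-edge-connected graph.

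If $|X|\ge4$, apply the second part of Proposition 4.1 to this graph. Then apply the first part to the rest of $\Gamma$, with $X$ as a bounded weight on a special edge. This gives (b). The factor $R$ is $O(V\max w_\ell)$, with the maximum over this component, because its response momenta are sums of its other momenta and of link momenta.

Otherwise $X$ is a sunset, a triangle, or a vertex with a loop. Its internal edges must carry a response half. In the first two cases $X$ would otherwise have been removed as a piece, and in the third a gap would vanish. Let $v$ be the earliest of these halves. If $\Gamma$ is empty, let $v$ be the earliest response half of the component.

We claim that $t_v$ lies in the window of $X$ or in the window of a piece. The second column of the table in Section 3.2 then gives (b).

Following response lines shows that $t_v$ is earlier than some vertex of $X$, or earlier than the source half if $\Gamma$ is empty. So if $t_v$ is not in the window of $X$, both neighbours of $v$ in the reduced diagram are later than $v$. The line going down from $v$ therefore enters a chain of pieces, which ends at a vertex later than $v$.

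By (Adm), some piece of this chain has its top later than $t_v$. Take the first such piece. The vertex by which the chain enters it is earlier than $t_v$, since otherwise the preceding pieces would violate (Adm). So its window contains $t_v$. ∎

### 5.4. Completion of the proof

*The case $b=0$.* If the reduced diagram has a two-edge cut, let $X$ be a minimal side of such a cut that avoids the root. It is not a piece, and it is not a single vertex, since a gap would then vanish. So $|X|\ge4$.

If there is no such cut, the reduced diagram is itself 4-edge-connected. It has at least four vertices, because one vertex gives a vanishing gap and the cases of two and three vertices were treated in Section 3.4.

In both cases Proposition 4.1 gives (3.1) with an additional factor $\alpha^{1+c}$. For $\|\cdot\|_1$ we omit the improvement for $K_5$.

*The case $b\ge1$.* Choose a spanning tree of the graph of components and links. Assign to each non-root component its link toward the root. Starting from the root, integrate over the time and the parameter $z$ of these links, using (5.2). By Lemma A.2, the link of a component contributes $g(\xi)$, where
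$$g(\xi)=\alpha W(\xi)\quad(\xi\ne0),\qquad g(0)=\alpha TL^{-d}.$$
For $|\xi|\lesssim\varepsilon$ we have
$$g\lesssim\alpha\min(T,L),\qquad|\xi|\,g(\xi)\lesssim\alpha,\qquad\sum\nolimits^*_{|\xi|\lesssim\varepsilon}g(\xi)\lesssim\varepsilon^d\alpha^\eta .\tag{5.3}$$
Each of the other $\varkappa$ links contributes $\alpha T\asymp\alpha^{-1}$ from its time, and $\varepsilon^d$ from the sum over its momentum.

We now combine each component with its link.

* A relay in case (b) contributes $\alpha\min(T,L)(\alpha^{1+c}+\beta)\lesssim\alpha^c$.
* A relay in case (a) with a single response half has the same $|\xi|$ on both links, and contributes $\alpha$.
* Any other relay contributes at most $\alpha^{-1}\varepsilon=\alpha^{-\eta}$.
* A component that is not a relay contributes at most $\alpha^{-1}$.

By (5.1), the last two kinds and the links outside the tree together contribute
$$\big(\alpha^{-2\eta}\alpha^{-2}\varepsilon^3\big)^\varkappa=\alpha^{(1-5\eta)\varkappa}.$$
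They account for at most $4\varkappa$ links. So for $\varkappa\ge2$ the total is $O(\alpha^{3/2+cb})$.

If $\varkappa=1$, the links form a cycle and all carry $\pm\xi$. At most one non-root component is not a relay, and for it we use the last bound in (5.3). The total is at most $\alpha^{-1}\varepsilon^3\alpha^{c(b-2)}$, which is again $O(\alpha^{3/2+cb})$.

By Proposition 4.1, $\rho$ is at most a constant times the sum of $b$, the number of type 1 vertices, and the number of triangles and sunsets that are not bare. So the gains absorb the losses $L^{o(1)}$. We obtain (3.1) with an additional factor $\alpha^{3/2}$.

For $\|\cdot\|_1$, we do not apply Lemma 5.1 to the component containing the largest weight. This loses at most $\alpha^{-1-c}$, which is acceptable. Summing by Section 3.3 proves Proposition 2.3. ∎

## 6. Proof of Theorem 1.2

### 6.1. The one-loop term does not vanish

Let $p_1,p_2,p_3,k_0$ be the vertices of a nondegenerate rectangle, so that $p_1-p_2+p_3=k_0$ and $\Omega=0$. Take
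$$\varphi_{\rm in}=a_1\psi_1+a_2\psi_2+a_3\psi_3+a_4\psi_4,\qquad a_i>0,$$
where $\psi_1,\dots,\psi_4$ are narrow nonnegative bumps of integral one, centered at $p_1,p_2,p_3$ and at a generic point $q$. Then $\varphi_{\rm in}$ vanishes near $k_0$, and $\mathcal K(\varphi_{\rm in})(k_0)>0$. Let $G>0$ be the coefficient of $a_1a_2a_3$ in this last quantity.

We compute the coefficient of $a_1a_2a_3a_4$ in $\mathcal K_1(\varphi_{\rm in})(k_0)$. In each term of (1.1), three of the four factors $\varphi_{\rm in}$ are evaluated at points that form a quadruple with $k_0$. Since $q$ is generic, these points lie near $p_1,p_2,p_3$. The fourth factor lies on a double line and is evaluated near $q$.

Use $\int_0^\infty e(s\Omega)\,ds=\frac12\delta(\Omega)+\frac i{2\pi}\,\mathrm{p.v.}\frac1\Omega$. The denominators involving $q$ do not vanish, so the imaginary part selects $\delta(\Omega)$ for the rectangle. As the bumps shrink, the coefficient is $(H(q)+o(1))\,G$, for a rational function $H$.

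The first two terms of $\mathcal B_\varphi$ each contribute $-1/(\pi Q(q))$ to $H$, where
$$Q(q)=|q|^2+|p_1+p_3-q|^2-|p_1|^2-|p_3|^2 .$$
The other terms contribute multiples of reciprocals of affine functions of $q$. These cannot cancel the pole on the sphere $Q=0$. So $H(q)\ne0$ for generic $q$, and we can choose the $a_i>0$ so that $\mathcal K_1(\varphi_{\rm in})(k_0)\ne0$.

Now $\varphi^{(1)}(\tau)=\tau\mathcal K_1(\varphi_{\rm in})+O(\tau^2)$. If $\gamma\le\gamma_*$, then $\beta\le\alpha$. Applying (1.2) with a small fixed $\tau$ and a lattice point $k$ closest to $k_0$ shows that the error is $\gtrsim\alpha$.

### 6.2. Revivals

Let $\gamma>\gamma_*\ge4/5$, so that $\alpha=o(\beta)$. Keep the same $\varphi_{\rm in}$ and $k$, and put $S(s)=\sum^*e(s\Omega)f_{\varphi_{\rm in}}$. Replacing $\varphi$ by $\varphi_{\rm in}$ in (2.4) gives
$$n(t,k)-\varphi(\tau,k)=4\alpha^2\,\mathrm{Re}\int_L^t(t-s)S(s)\,ds+O(\alpha+\tau^{d+1}\beta).$$

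Fix $\tau$ and set $Q=L^{2+1/100}/t$, so that $Q^2\le L^{9/10}$. Suppose that $s=aL^2/(2q)+\sigma$, with $(a,q)=1$, $q\le Q$ and $|\sigma|\le Q$. Then
$$e(s\Omega)=e\big(-a(Lx)\cdot(Ly)/q\big)\,e(\sigma\Omega).$$
The first factor is periodic and has mean $q^{-d}$. Its other frequencies have size at least $L/q$, which exceeds $1+|\sigma|$ by a power of $L$. Poisson summation gives
$$S(s)=q^{-d}\int e(\sigma\Omega)f_{\varphi_{\rm in}}\,dk_1dk_3+O(L^{-A}).$$

By (A.1), the remaining $s\in[L,t]$ contribute $O(Q^{2-d}t/L^2+Q^{1-d}\beta)=o(\beta)$ to $\int|S|$. Integrating in $\sigma$, we obtain
$$n(t,k)-\varphi(\tau,k)=4\alpha^2\mathcal K(\varphi_{\rm in})(k)\sum_{\substack{a\ge1,\ q\le Q\\(a,q)=1}}q^{-d}\Big(t-\frac{aL^2}{2q}\Big)_++o(\beta)+O(\tau^{d+1}\beta).$$
All terms of the sum are nonnegative. Those with $a=1$ and $L^2/t\le q\le2L^2/t$ already contribute $\gtrsim\tau^d\beta$. Taking $\tau$ small completes the proof. ∎

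## Appendix A. Lattice lemmas

All bounds are uniform in the positions of the boxes, in the vectors $a,a'$ and in the levels $m,m'$. Recall that $T\le L^2$.

**Lemma A.1.** *For bumps $\chi_1,\chi_2$ and $x$ in a box,*
$$\sum\nolimits^*_x\langle2sx+a\rangle_L^{-A}+\Big|\sum\nolimits^*_{x,y}\chi_1(x)\chi_2(y)\,e(2s\,x\cdot y+a\cdot x+a'\cdot y)\Big|\lesssim\omega(s)^d,$$
$$\Big|\sum\nolimits^*_x\chi_1(x)\,e(2s|x|^2+a\cdot x)\Big|\lesssim\omega(s)^{d/2}.$$
*If $s=lL^2/(2q)+\sigma$, with $(l,q)=1$, $q\le L$ and $|\sigma|\le L/(2q)$, then*
$$\omega(s)\lesssim q^{-1}\langle\sigma\rangle^{-1}.\tag{A.1}$$
*For $p>2$, $s_1\ge0$ and $t\le T$,*
$$\int_{s_1}^t\omega^p\lesssim\langle s_1\rangle^{1-p}+(t/L^2)^{p-1},\qquad\int_0^ts\,\omega^d\lesssim1+t\,(t/L^2)^{d-1}.\tag{A.2}$$

*Proof.* Take two points of a unit cube whose images under $x\mapsto2sx+a$ lie in one unit cube modulo $L$. Each coordinate of their difference is counted by $\omega$. This bounds the first sum. Poisson summation in $y$ reduces the second sum to the first, and squaring reduces the third to the first.

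An integer $h$ counted by $\omega$ has $O(1)$ possible residues modulo $q$. In each residue class it lies in $O(1)$ intervals of length $O(L/\langle\sigma\rangle)$. Since $q\langle\sigma\rangle\lesssim L$, this gives (A.1).

By Dirichlet's theorem these arcs cover every $s$. The arc with $l=0$ gives the first terms in (A.2). The other arcs meeting $[0,t]$ have $1\le l\le4qt/L^2$, and contribute
$$\sum_{q\ge L^2/4t}(qt/L^2)\,q^{-p}\lesssim(t/L^2)^{p-1}.\qquad∎$$

**Lemma A.2.** *For $\xi\in\mathbb Z_L^d\setminus\{0\}$ and $z$ in a box,*
$$T\sum\nolimits^*_z\mathbf 1_{|\xi\cdot z-m|\le1/T}+\int_0^T\langle2t\xi+a\rangle_L^{-d-1}\,dt\lesssim W(\xi)\lesssim\min\Big(T,\frac1{|\xi|}+\frac TL\Big).$$
*On any box with the origin removed, $\|W\|_2\lesssim1$ and $\|W\mathbf 1_{W>M}\|_2^2\lesssim M^{-1}+\alpha^c$ for $M\ge1$.*

*Proof.* The sum is bounded by taking differences of points. For the integral, majorize a unit cube by a nonnegative function with Fourier support in the unit ball. Majorize $[0,T]$ by one with Fourier support in $[-1/T,1/T]$, and apply Poisson summation. The upper bound on $W$ follows by fixing all coordinates but one.

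Write $L\xi=g\zeta$, with $g\in\mathbb N$ and $\zeta\in\mathbb Z^d$ primitive. In a cube of side $O(L)$, a hyperplane orthogonal to $\zeta$ contains $O(L^{d-2}+L^{d-1}/|\zeta|)$ integer points. Indeed, either these points lie in a smaller affine subspace, or they span the hyperplane, whose lattice has covolume $|\zeta|$. There are $O(1+L^2/(Tg))$ relevant hyperplanes. Hence
$$W(\xi)\lesssim1+\frac1{|\xi|}+\frac T{L|\zeta|}.$$
A given $\zeta$ occurs $O(1+L/|\zeta|)$ times in a box. So the square of the last term has normalized sum $O((T/L^2)^2\log L)$. The remaining claims follow because $|\xi|^{-2}$ is locally integrable for $d\geq3$. ∎

**Lemma A.3.** *Let $a\in\frac12\mathbb Z_L^d$, and let all variables range over boxes. Then*
$$\sum\nolimits^*_z\mathbf 1_{||z-a|^2-m|\le1/T}\le\frac{L^{o(1)}}T,\qquad\sum\nolimits^*_{x,y\ne0}\mathbf 1_{|x\cdot y-m|\le1/T}\,|F(\ell)|\le\frac{L^{o(1)}}T\|F\|_2,$$
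*where $\ell$ is $x$, $y$ or $x+y$. If $R\ge1$ and $|z-a|\lesssim R$ on the box, then*
$$\sum\nolimits^*_z\mathbf 1_{||z-a|^2-m|\le1/T}\,\mathbf 1_{|\xi\cdot z-m'|\le1/T}\lesssim\Big(\frac1{T|\xi|}+\frac1L\Big)\Big(\frac1T+\frac RL\Big).$$

*Proof.* For the first bound, fix all but two coordinates and rescale by $L$. There are $O(L^2/T)$ possible circles, and each has $L^{o(1)}$ integer points in a square of side $O(L)$. This is the divisor bound if the radius is at most $L^4$; a larger circle has at most two such points.

For the second bound with $\ell=x$ or $\ell=y$, sum over the other variable, and use Cauchy–Schwarz and Lemma A.2. For $\ell=x+y$, use the first bound.

For the third, replace lattice points by cubes of side $1/L$. The linear constraint gives a slab of thickness $O(1/(T|\xi|)+1/L)$. On each hyperplane of this slab, which has dimension at least two, the quadratic constraint leaves measure $O(1/T+R/L)$. ∎
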